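\documentclass[12pt,a4paper]{article}
\usepackage{times}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{definition}{Definition}
\newtheorem{result}{Result}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}

\title{\textbf{Variance partitioning and admissible confidence sets that dominate the usual sphere}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The usual confidence sphere for a normal mean is inadmissible in dimension $p\ge3$. This has been known since the 1960s, but to our knowledge no explicit improvement has been shown to be admissible itself. We construct one, as a highest posterior density region under a prior on the proportion of total variance that is due to the signal. For every $p\ge3$, and whenever the squared radius of the sphere is at least $p$, the region has strictly larger coverage at every parameter value, has strictly smaller volume at every observation, and is admissible. For a fixed confidence level above one half and large $p$, the prior can be proper. We also prove domination in all dimensions $p\ge3$ for regions proposed by Faith in 1976, previously available for $p=3$ and $p=5$, and we show that every superharmonic prior generates a region with guaranteed frequentist coverage.
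\end{abstract}

\noindent{\footnotesize\textsc{Keywords:} admissibility; confidence sets; hierarchical Bayes; shrinkage; superharmonic prior; variance partitioning}

\section{Introduction}

When rates or treatment effects are estimated for many areas at once, the raw estimates are routinely shrunk towards a common value. The practice has firm support: with three or more normal means, there are hierarchical Bayes estimators that beat the raw estimates whatever the truth and that cannot be beaten in turn \citep{S71,Br71}. The support for the accompanying statement of uncertainty is weaker. A region derived from the same model may be smaller than the classical one, but it need not keep its coverage when the means do not resemble a sample from the prior.

The search for better confidence sets goes back to \citet{St62}. \citet{Br66} and \citet{J67} proved that the usual sphere is inadmissible in dimension $p\ge3$, and \citet{J69} proved that it is admissible for $p\le2$. \citet{HC82,HC84} showed that recentring it at a suitable positive-part James--Stein estimator raises the coverage, with no change in volume. \citet{Sh89} and \citet{TB97} kept the coverage and lowered the volume, the latter by combining analysis with numerical calculation.

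Bayesian and empirical Bayes regions aim at both gains together, and have proved harder to analyse. \citet{F76} proposed regions based on multivariate $t$ priors. According to the review of \citet{CH12}, on which we rely for this work, domination was established only for $p=3$ and $p=5$. The sets of \citet{Be80}, \citet{CH83} and \citet{Sa05} are supported by expansions and numerical evidence. One can also minimize a weighted expected volume subject to exact coverage \citep{BCH95,E06}, but this does not control the volume at each observation. We know of no explicit set that has been proved both to dominate the sphere and to be admissible in terms of coverage and volume.

Our prior has an analogue in disease mapping. \citet{FVR} write a sum of Gaussian effects through its total variance and the proportion attributed to each term, and they specify the prior on the proportions. Our prior can be written as a similar variance partitioning (VP) between signal and noise. In that case the proportion is the complement of the shrinkage factor on which \citet{S71} placed his prior. A partition appears in three places here. Monotonicity in the unstructured part of the variance gives coverage for structured effects. Minimizing over the proportion gives a bound on the volume. Finally, a signal that carries at least half of the variance can be partitioned again, into a smaller signal and a copy of the noise, and this gives admissibility with respect to expected volume.

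Section 2 fixes the criteria and the regions under study. Section 3 introduces the VP prior and states the main result. Two examples follow in Section 4, and Section 5 discusses what remains open. All proofs are in Appendix A.

\section{Confidence sets for a normal mean}

Let $X\sim N_p(\theta,I)$ with $p\ge3$; a known covariance matrix reduces to this case by a linear transformation. Fix $0<\alpha<1$ and define $c$ by $\PP(\chi^2_p>c^2)=\alpha$. The usual sphere is $C_0(x)=\{\theta:|x-\theta|\le c\}$. We write $\varphi$ for the $N_p(0,I)$ density and $\varphi_c$ for its value at radius $c$.

A confidence set is a measurable subset $C$ of $\R^p\times\R^p$, with sections $C(x)$. It is judged by its coverage $\PP_\theta(\theta\in C(X))$ and its Lebesgue volume $\Vol C(x)$. Adding a fixed point to every section costs no volume, so admissibility has to be understood up to null sets \citep{J69}.

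\begin{definition}[Admissibility]
A confidence set $C$ is \emph{admissible} if every $C'$ with
\[
\PP_\theta(\theta\in C'(X))\ge\PP_\theta(\theta\in C(X))\ \text{ for all }\theta,
\qquad \Vol C'(x)\le\Vol C(x)\ \text{ for almost all }x,
\]
coincides with $C$ outside a null set of pairs $(x,\theta)$. It is \emph{strongly admissible} if the same conclusion holds when the second condition is weakened to $\E_\theta\Vol C'(X)\le\E_\theta\Vol C(X)$ for all $\theta$.
\end{definition}

\subsection{Regions generated by a prior}

To a positive prior density $\pi$, proper or not, we attach the region
\begin{equation}\label{eq:region}
C_\pi(x)=\left\{\theta:\ |x-\theta|^2\le c^2+2\log\frac{\pi(\theta)}{\pi(x)}\right\}.
\end{equation}
This is a highest posterior density region. It collects the points whose posterior density is at least $e^{-c^2/2}$ times the posterior density at $\theta=x$. A flat prior returns $C_0$, and the priors $(a+|\theta|^2)^{-b/2}$ return Faith's regions.

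\subsection{Coverage under superharmonic priors}

A twice continuously differentiable function $u$ is superharmonic if $\Delta u\le0$. Superharmonic priors yield minimax point estimators \citep{St81} and minimax predictive densities \citep{GLX06}. Our first result is a counterpart for coverage. Put
\begin{equation}\label{eq:eta}
t=\frac{c^2}{2},\qquad \eta=\frac{t^{p/2-1}e^{-t}}{\alpha\,\Gamma(p/2)}.
\end{equation}
The number $\eta$ is the hazard rate at $t$ of the Gamma distribution with shape $p/2$ and rate one, so $0<\eta<1$.

\begin{result}\label{res:cov}
Let $p\ge3$ and let $\pi$ be positive and twice continuously differentiable. Then
\[
\PP_\theta(\theta\in C_\pi(X))\ge1-\alpha\qquad\text{for every }\theta
\]
under either of the following conditions:
\begin{enumerate}
\item $\pi$ is superharmonic;
\item $\pi^\epsilon$ is superharmonic for some $\epsilon\ge\eta$, and $|\nabla\log\pi|\le c/3$ everywhere.
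\end{enumerate}
The inequality is strict at each $\theta$ where $\Delta\pi$, respectively $\Delta\pi^\epsilon$, is negative.
\end{result}

The proof is given in Appendix \ref{app:cov}. No symmetry of $\pi$ is required, and the first condition does not involve the level.

\section{Partitioning the variance between signal and noise}

Suppose that $\theta\mid A\sim N_p(0,AI)$. Each coordinate of $X$ then has total variance $1+A$, and the signal accounts for the proportion $\gamma=A/(1+A)$. We take
\begin{equation}\label{eq:gamma}
\pi(\gamma)\propto\gamma^{(p-b)/2-1}(1-\gamma)^{(b-p)/2-1}\exp\left(-\frac{a}{2\gamma}\right),
\qquad\gamma_0<\gamma<1,
\end{equation}
where $a>0$, $b>0$ and $0\le\gamma_0<1$. The parameter $b$ governs the behaviour near $\gamma=1$, where there is no shrinkage, and the prior is proper exactly when $b>p$. The parameters $a$ and $\gamma_0$ guard against excessive shrinkage. With $\kappa=(1-\gamma)/\gamma$ and $\kappa_0=(1-\gamma_0)/\gamma_0\in(0,\infty]$, the implied density of $\theta$ is, up to a constant,
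\begin{equation}\label{eq:prior}
\pi(\theta)=\int_0^{\kappa_0}\kappa^{b/2-1}\exp\left\{-\frac{\kappa}{2}(a+|\theta|^2)\right\}d\kappa .
\end{equation}
We call this the VP prior. It is proportional to $(a+|\theta|^2)^{-b/2}\,\PP\{\chi^2_b<\kappa_0(a+|\theta|^2)\}$, so $\gamma_0=0$ gives Faith's family.

\subsection{Domination and admissibility}

\begin{result}\label{res:main}
Let $p\ge3$ and $0<\alpha<1$, and let $\pi$ be the VP prior with
\begin{equation}\label{eq:cond}
0<b\le(p-2)\min\left\{\frac{c^2}{p},\frac1\eta\right\},\qquad a\ge3c^2,\qquad0\le\gamma_0<1.
\end{equation}
Then $C_\pi(x)$ is a convex set containing $x$, and:
\begin{enumerate}
\item $\PP_\theta(\theta\in C_\pi(X))>1-\alpha$ for every $\theta$.
\item $\Vol C_\pi(x)<\Vol C_0(x)$ for every $x$.
\item If $b\ge p-2$, then $C_\pi$ is admissible. If in addition $\gamma_0\ge1/2$, it is strongly admissible.
\end{enumerate}
\end{result}

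The proof is given in Appendices \ref{app:prior}--\ref{app:adm}. Since $\eta<1$, the choice
\[
b=p-2,\qquad a=3c^2,\qquad\gamma_0=1/2
\]
satisfies \eqref{eq:cond} whenever $c^2\ge p$. It gives a strongly admissible set that strictly improves on the sphere in both respects. The condition $c^2\ge p$ means $\alpha\le\PP(\chi^2_p>p)$, a bound that is about $0.39$ for $p=3$ and tends to $1/2$. With $\gamma_0=0$, parts 1 and 2 give an explicit range of dominating Faith regions for every $p\ge3$ and every level.

\subsection{The choice of the tail parameter}

Condition \eqref{eq:cond} allows a proper prior when $c^2>p^2/(p-2)$ and $\eta<1-2/p$. For fixed $\alpha<1/2$ both hold for all large $p$, because $c^2-p$ grows like $\sqrt p$ and $\eta=O(p^{-1/2})$. For instance, $p=10$ and $\alpha=0.05$ give $c^2\approx18.31$ and $\eta\approx0.62$, so every $b\le12$ is allowed. The values $b=11$ and $\gamma_0=0$ correspond to a multivariate Cauchy prior.

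The bound $b\le(p-2)c^2/p$ cannot be relaxed. Take $\gamma_0=0$, $x=(r,0,\dots,0)$ and $\theta=x+v$. As $r\to\infty$, uniformly for bounded $v$,
\[
2\log\frac{\pi(x)}{\pi(\theta)}=\frac{2bv_1}{r}+\frac{b(|v|^2-2v_1^2)}{r^2}+O(r^{-3}).
\]
The function $\log\pi$ is Lipschitz, so $v$ stays bounded on $C_\pi(x)$. Completing the square places the region between two ellipsoids, and
\[
\frac{\Vol C_\pi(x)}{\Vol C_0(x)}=1+\frac{b}{2r^2}\left\{\frac{pb}{c^2}-(p-2)\right\}+O(r^{-3}).
\]

\section{Examples}

\subsection{Exchangeable effects}

\subsubsection{Model}
With $b=p-2$, $a=3c^2$ and $\gamma_0=0$, the region has the closed form
\begin{equation}\label{eq:closed}
C(x)=\left\{\theta:\ |x-\theta|^2+(p-2)\log\frac{3c^2+|\theta|^2}{3c^2+|x|^2}\le c^2\right\}.
\end{equation}

\subsubsection{Results}
For $c^2\ge p$, this set dominates the sphere and is admissible. At the origin the gains are easy to evaluate. Let $v_-$ and $v_+$ be the positive solutions of $v_\pm=1\pm(p-2)c^{-2}\log(1+v_\pm/3)$. Then the volume ratio at $x=0$ is $v_-^{p/2}$, and the coverage at $\theta=0$ is $\PP(\chi^2_p\le c^2v_+)$; see Table \ref{tab:origin}. As $p\to\infty$, $v_-$ tends to about $0.77$, so the volume ratio decays exponentially.

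\begin{table}[ht]
\centering\small
\caption{The region \eqref{eq:closed} at nominal level $0.95$.}\label{tab:origin}
\begin{tabular}{rcc}
\hline
$p$ & volume ratio at $x=0$ & coverage at $\theta=0$\\
\hline
4 & 0.89 & 0.961\\
10 & 0.55 & 0.978\\
20 & 0.21 & 0.990\\
\hline
\end{tabular}
\end{table}

\subsection{Structured and unstructured effects}

\subsubsection{Model}
Let $W$ be a known positive semi-definite matrix, such as the covariance of a scaled and constrained spatial or spatio-temporal field. As in \citet{R16}, let
\[
\theta\mid\sigma^2,\phi\sim N_p\bigl(0,\sigma^2\{(1-\phi)I+\phi W\}\bigr),
\]
where $\phi$ is the structured proportion of the total variance $\sigma^2$. Write $w(A,B)$ for the implied prior density of $A=\sigma^2(1-\phi)$ and $B=\sigma^2\phi$. We consider
\[
C^*(x)=\{\theta:\pi(\theta\mid x)\ge\varphi_c\},
\]
the generalized Bayes rule for the loss $\varphi_c\Vol C-1\{\theta\in C\}$.

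\subsubsection{Results}

\begin{result}\label{res:struct}
Suppose that $w(A,B)$ is nondecreasing in $A$ and that the marginal density of $X$ is positive and finite. Then $\PP_\theta(\theta\in C^*(X))\ge1-\alpha$ for every $\theta$ and every $\alpha$.
\end{result}

The proof is given in Appendix \ref{app:struct}. Taking $W=0$ and $w$ free of $A$ covers Stein's harmonic prior $|\theta|^{2-p}$. As a second case, give $\sigma^2$ the improper density $\sigma$ and, independently, give $\phi$ a density proportional to $\phi^{-1/2}e^{-\vartheta\sqrt\phi}$, $\vartheta>0$. This is the penalized complexity form that \citet{FVR} derived for an interaction proportion. Then
\[
w(A,B)\propto B^{-1/2}\exp\bigl\{-\vartheta\sqrt{B/(A+B)}\bigr\},
\]
which increases with $A$. If $W$ has rank at least two, integrating out $B$ bounds the marginal density by a multiple of $\int_0^\infty(1+A)^{(1-p)/2}dA$, which is finite for $p\ge4$. Coverage is then guaranteed even if $W$ describes the true means poorly.

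\section{Discussion}

A prior on one variance proportion yields explicit confidence sets that dominate the usual sphere and admit no further improvement. This brings set estimation into line with point estimation, including the availability of proper priors in high dimensions.

Several limits should be noted. Our admissible examples require $c^2\ge p$; at lower confidence levels we prove domination only. The constant in $a\ge3c^2$ has not been optimized, and a smaller one would allow stronger shrinkage. For structured effects we prove coverage, but neither a smaller volume nor admissibility. The threshold in \eqref{eq:region} is not set to make the posterior probability equal to $1-\alpha$, and we make no claim about regions calibrated in that way. Unknown noise variances and non-Gaussian likelihoods also lie outside the present results.

\appendix

\section{Proofs}

\subsection{Proof of Result \ref{res:cov}}\label{app:cov}

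Write $z=\rho\omega$ with $\rho=|z|$, put $s=\rho^2/2$, and let $\E_\omega$ denote the uniform average over unit vectors.

\begin{lemma}\label{lem:green}
Let $\epsilon>0$ and let $u$ be a positive superharmonic function on $\R^p$ with $u(0)=1$. Put $\beta(z)=e^{\epsilon(t-s)}$ and $K=\{u<\beta\}$. Then
\begin{equation}\label{eq:green}
\E_\omega\int_0^\infty1_{K^c}(\rho\omega)\,\epsilon e^{\epsilon(t-s)}\,ds\le1,
\end{equation}
and the inequality is strict if $\Delta u(0)<0$.
\end{lemma}

\begin{proof}
The set $K$ is open and contains the origin. By the minimum principle, $u(z)\ge\rho^{2-p}\min_{|z'|=1}u(z')$ for $\rho\ge1$, so $K$ is bounded. The function
\[
H(v)=(c^2-2\epsilon^{-1}\log v)^{1-p/2},\qquad0<v<e^{\epsilon t},
\]
is increasing. Set $H(v)=\infty$ for $v\ge e^{\epsilon t}$, and let $\zeta=\{\rho^{2-p}-H(u)\}_+$. Then $\zeta$ is positive exactly on $K$ and is locally Lipschitz away from the origin. Near the origin $\zeta=O(\rho^{2-p})$ and $|\nabla\zeta|=O(\rho^{1-p})$, so integration by parts produces no boundary term. Hence
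\[
0\le\int\zeta(-\Delta u)\,dz=\int\nabla\zeta\cdot\nabla u\,dz
=-(p-2)\int_K\rho^{1-p}\,\partial_\rho u\,dz-\int_KH'(u)|\nabla u|^2dz .
\]
In polar coordinates this gives
\begin{equation}\label{eq:flux}
\E_\omega\int_0^\infty1_K\,\partial_\rho u\,d\rho\le0,
\end{equation}
strictly if $\Delta u(0)<0$.

Along each ray, $\min(u,\beta)$ is locally Lipschitz, starts at one and tends to zero. Its derivative is $\partial_\rho u$ on $K$ and $\partial_\rho\beta$ almost everywhere on $K^c$. Therefore
\[
-1=\int_0^\infty1_K\,\partial_\rho u\,d\rho-\int_0^\infty1_{K^c}\,\epsilon e^{\epsilon(t-s)}ds .
\]
Averaging over $\omega$ and using \eqref{eq:flux} proves the lemma.
\end{proof}

We also need an elementary observation. If $\psi(0)=0$ and $|\nabla\psi|\le c/3$, then $G(z)=t-|z|^2/2+\psi(z)$ satisfies
\begin{equation}\label{eq:ray}
G\ge\frac{5c^2}{24}\quad\text{for }\rho\le\frac c2,\qquad
\partial_\rho G\le-\frac c6\quad\text{for }\rho\ge\frac c2 .
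\end{equation}
In particular, $G$ changes sign exactly once on each ray.

Now fix $\theta$ and put $Z=X-\theta$. Apply Lemma \ref{lem:green} to $u(z)=\{\pi(\theta+z)/\pi(\theta)\}^\epsilon$, with $\epsilon=1$ under the first condition. By \eqref{eq:region}, $Z\in K$ implies $\theta\in C_\pi(X)$. The variable $|Z|^2/2$ is Gamma with shape $p/2$ and is independent of the direction of $Z$.

\medskip\noindent\textbf{First condition.}
Let $D=1_K-1\{s<t\}$. We have $D\ge0$ for $s\ge t$ and $D\le0$ for $s<t$, so $Ds^{p/2-1}\ge Dt^{p/2-1}$. Thus
\begin{align*}
\PP(Z\in K)-(1-\alpha)&=\frac1{\Gamma(p/2)}\,\E_\omega\int_0^\infty Ds^{p/2-1}e^{-s}ds\\
&\ge\frac{t^{p/2-1}e^{-t}}{\Gamma(p/2)}\left\{1-\E_\omega\int_0^\infty1_{K^c}\,e^{t-s}ds\right\}\ge0 .
\end{align*}

\noindent\textbf{Second condition.}
Apply \eqref{eq:ray} with $\psi(z)=\log\{\pi(\theta)/\pi(\theta+z)\}$. It shows that $K$ meets each ray in an interval $0\le s<s(\omega)$. So \eqref{eq:green} reads $\E_\omega e^{\epsilon(t-s(\omega))}\le1$. The Gamma survival function $\bar F$ is log-concave, and its tangent bound at $t$ is $\bar F(s)\le\alpha e^{\eta(t-s)}$. Since $\eta\le\epsilon$, Jensen's inequality gives
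\[
\PP(Z\notin K)=\E_\omega\bar F(s(\omega))\le\alpha\left\{\E_\omega e^{\epsilon(t-s(\omega))}\right\}^{\eta/\epsilon}\le\alpha .
\]
In both cases strictness follows from strictness in Lemma \ref{lem:green}.\qed

\subsection{Proof of Result \ref{res:main}: convexity and coverage}\label{app:prior}

The next lemma compares the VP prior with Faith's family. Its proof uses the cut criterion of \citet{KN63}.

\begin{lemma}\label{lem:touch}
Let $\pi$ be given by \eqref{eq:prior}. For each $x$ there is $a_x\ge a$ such that
\begin{equation}\label{eq:touch}
\frac{\pi(\theta)}{\pi(x)}\le\left(\frac{a_x+|\theta|^2}{a_x+|x|^2}\right)^{-b/2}\qquad\text{for all }\theta .
\end{equation}
\end{lemma}

\begin{proof}
If $\kappa_0=\infty$, equality holds with $a_x=a$. Otherwise let $f$ be the Gamma density with shape $b/2$ and rate $(a+|x|^2)/2$, conditioned on $(0,\kappa_0)$. Conditioning lowers the mean, which therefore equals $b/(a_x+|x|^2)$ for some $a_x>a$. Let $g$ be the Gamma density with the same shape and with rate $(a_x+|x|^2)/2$, so that $f$ and $g$ have the same mean.

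The ratio $f/g$ increases on $(0,\kappa_0)$ and vanishes beyond. Hence $f\ge g$ on some interval $(\kappa_1,\kappa_0)$ and $f\le g$ outside it. Let $h(\kappa)=\exp\{-\kappa(|\theta|^2-|x|^2)/2\}$, and let $l$ be the affine function that agrees with $h$ at $\kappa_1$ and $\kappa_0$. By convexity of $h$, we have $(h-l)(f-g)\le0$. Since $\int l(f-g)=0$, it follows that $\int hf\le\int hg$, which is \eqref{eq:touch}.
\end{proof}

The two sides of \eqref{eq:touch} agree at $\theta=x$. Their gradients therefore agree there and their Hessians are ordered, also after taking logarithms or positive powers. Condition \eqref{eq:cond} gives $b<c^2\le a/3$. We obtain
\begin{equation}\label{eq:grad}
|\nabla\log\pi(x)|=\frac{b|x|}{a_x+|x|^2}\le\frac b{2\sqrt a}<\frac c3,
\qquad\nabla^2\log\pi(x)\preceq\frac b{8a}I\prec I,
\end{equation}
and, with $\epsilon=(p-2)/b$,
\[
\Delta\pi^\epsilon(x)\le-\frac{p(p-2)a_x}{(a_x+|x|^2)^2}\,\pi^\epsilon(x)<0 .
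\]
The Hessian bound makes $|x-\theta|^2-2\log\pi(\theta)$ convex in $\theta$, so $C_\pi(x)$ is convex. It contains $x$ by definition. Since $\epsilon\ge\eta$ by \eqref{eq:cond}, the second condition of Result \ref{res:cov} holds and gives part 1.\qed

\subsection{Proof of Result \ref{res:main}: volume}\label{app:vol}

By Lemma \ref{lem:touch}, it suffices to treat $\gamma_0=0$ and all $a\ge3c^2$. Divide $x$ and $\theta$ by $c$, and divide $a$ and $b$ by $c^2$. Put $b_0=1-2/p\in[1/3,1)$, so that now $0<b\le b_0$ and $a\ge3$. Write
\[
r=|x|,\qquad M=a+r^2,\qquad\xi=r^2/M,\qquad\lambda=b/M .
\]
We must show that
\[
C=\left\{\theta:|\theta-x|^2+b\log\frac{a+|\theta|^2}{M}\le1\right\}
\]
has smaller volume than the unit ball. We do so by enclosing its Steiner symmetral in an ellipsoid.

\medskip\noindent\textbf{Step 1: chords.}
The gradient of $b\log(a+|\theta|^2)$ has norm at most $1/\sqrt3$. On $C$ we thus have $|\theta-x|^2\le1+|\theta-x|/\sqrt3$, whence $|\theta-x|^2\le2$.

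Choose coordinates with $x=(r,0)$ and $\theta=(y,z)\in\R\times\R^{p-1}$. Fix $z$ for which the section of $C$ is an interval $[\bar y-\ell,\bar y+\ell]$ with $\ell>0$. Put
\[
\rho^2=\ell^2+|z|^2,\qquad N_\pm=a+|z|^2+(\bar y\pm\ell)^2 .
\]
Averaging $|\theta-x|^2\le2$ over the two endpoints gives $\rho^2\le2$. At both endpoints the inequality defining $C$ is an equality. Subtracting these equalities gives $4\ell(r-\bar y)=b\log(N_+/N_-)$. So $r-\bar y$ has the sign of $\bar y$, which forces $0\le\bar y\le r$. Averaging them gives
\begin{equation}\label{eq:chord}
\rho^2+(r-\bar y)^2+b\log\frac{\sqrt{N_+N_-}}M=1 .
\end{equation}
With $d=a+|z|^2$,
\[
N_+N_-=(d+\bar y^2)^2+2(d-\bar y^2)\ell^2+\ell^4\ge\left(d+\bar y^2+\frac{d-\bar y^2}{d+\bar y^2}\,\ell^2\right)^2 .
\]
The fraction is at least $1-2\xi$, because $d\ge a$ and $\bar y^2\le r^2$. Hence
\begin{equation}\label{eq:u}
\sqrt{N_+N_-}\ge a+u+\bar y^2,\qquad
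u=|z|^2+(1-2\xi)\ell^2=|z|^2-\ell^2+\frac{2a\ell^2}M .
\end{equation}
Note that $-2\le u\le\rho^2$, so $a+u\ge1>b$.

\medskip\noindent\textbf{Step 2: minimizing over the proportion.}
Let $y$ minimize $(r-y)^2+b\log(a+u+y^2)$, and put $n=a+u+y^2$. Then $r-y=by/n$, that is, $y=\gamma r$ with $\gamma=n/(n+b)$. Put $k=(1-\gamma)r^2$. Since
\[
(r-y)^2=\frac{b\,y(r-y)}n\ge b\log\left\{1+\frac{y(r-y)}n\right\},
\]
the minimum is at least $b\log(a+u+ry)=b\log(M+u-k)$. By \eqref{eq:chord} and \eqref{eq:u},
\begin{equation}\label{eq:v}
\rho^2+b\log(1+v)\le1,\qquad v=(u-k)/M .
\end{equation}
We need two bounds on $k$. First, because $a+u\ge b$,
\[
0\le k=y(r-y)+(r-y)^2=b\left(1-\frac{a+u}n\right)\left(1+\frac bn\right)\le b .
\]
Second, $n=M+u-(1+\gamma)k\ge M+u-2b$, so $br^2=k(n+b)\ge k(M+u-b)$. This says that $k\le b\xi+k(b-u)/M$. Inserting it in \eqref{eq:v} gives
\begin{equation}\label{eq:R}
\rho^2+\lambda\left(u-b\xi-\frac RM\right)\le1,\qquad R=k(b-u)+M^2\{v-\log(1+v)\}.
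\end{equation}

\noindent\textbf{Step 3: the remainder.}
We claim that $R\le\frac53b_0+4\ell^2$.

If $v\ge0$, then \eqref{eq:v} gives $0\le k\le u\le\rho^2\le1$. Using $v-\log(1+v)\le v^2/2$, we get
\[
R\le u(1-u)+u^2/2\le1/2\le\tfrac53b_0 .
\]

If $v<0$, then $0<k-u\le b-u\le b+(2\xi-1)_+\ell^2\le b+\ell^2$. As $1/M\le(1-\xi)/3$ and $\ell^2\le2$,
\[
|v|\le\tfrac13(1-\xi)\{1+2(2\xi-1)_+\}\le\tfrac13 .
\]
The logarithmic series then gives $v-\log(1+v)\le v^2/2+|v|^3/\{3(1-|v|)\}\le\frac23v^2$. Thus
\[
R\le b(b+\ell^2)+\tfrac23(b+\ell^2)^2=\tfrac53b^2+\left(\tfrac73b+\tfrac23\ell^2\right)\ell^2\le\tfrac53b_0+4\ell^2 .
\]

\noindent\textbf{Step 4: the ellipsoid.}
Use the last expression for $u$ in \eqref{eq:u}. Its term $2a\ell^2/M$ absorbs the term $4\ell^2/M$ from the remainder. Since $b\xi\le b_0(1-3/M)$, inequality \eqref{eq:R} yields
\[
(1+\lambda)|z|^2+(1-\lambda)\ell^2\le T,\qquad T=1+\lambda b_0\left(1-\frac4{3M}\right).
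\]
So each chord of $C$ is no longer than the corresponding chord of an ellipsoid. The volume of that ellipsoid, relative to the unit ball, is $(T/Q)^{p/2}$, where $Q=(1+\lambda)^{1-1/p}(1-\lambda)^{1/p}$. The weighted geometric mean $Q$ is at least the weighted harmonic mean, so
\[
Q\ge\frac{1-\lambda^2}{1-b_0\lambda}\ge1+b_0\lambda-\lambda^2\ge1+\lambda b_0\left(1-\frac1M\right)>T .
\]
The second inequality uses $\lambda\le b_0$ and the third uses $\lambda\le b_0/M$. This proves part 2.\qed

\subsection{Proof of Result \ref{res:main}: admissibility}\label{app:adm}

We use the method of \citet{Bl51}. As in \citet{MS21}, the approximating priors modify the mixing distribution. Below, $L$ denotes positive constants that depend only on $p,c,a,b,\gamma_0$. Recall that $b\ge p-2\ge1$.

\medskip\noindent\textbf{Step 1: approximating priors.}
For $j\ge e^4$ put $\epsilon=(\log j)^{-1/2}\le1/2$. Define $\pi_j$ by inserting the factor $\kappa^\epsilon\min(1,j\kappa)$ in the integral \eqref{eq:prior}. By dominated convergence, $\pi_j\to\pi$ pointwise. Put $q_j=\log(\pi_j/\pi)$, $M=a+|x|^2$ and $\mu=M/j$. We claim that
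\begin{equation}\label{eq:bounds}
\pi_j(x)\le LM^{1-p/2-\epsilon}\min(1,1/\mu),\qquad
|\nabla q_j(x)|\le LD_j(x),
\end{equation}
where $D_j(x)=M^{-1/2}\{\epsilon+\min(1,\mu)^{1/2}\}$.

Let $V$ be a $\chi^2_b$ variable conditioned to lie below $M\kappa_0$. Since $M\ge a$, the probability of the conditioning event is bounded away from zero. Put $U=V^\epsilon\min(1,V/\mu)$. The substitution $V=M\kappa$ gives
\[
\frac{\pi_j(x)}{\pi(x)}=M^{-\epsilon}\,\E U,\qquad
\nabla q_j(x)=-\frac xM\,\frac{\operatorname{Cov}(V,U)}{\E U}.
\]
We have $\min(1,V^2)\le U/\min(1,1/\mu)\le\max(1,V^2)$. Hence $\E U/\min(1,1/\mu)$ lies between two positive constants, and $|\operatorname{Cov}(V,U)|\le L\,\E U$. Together with $\pi(x)\le LM^{-b/2}$, this proves the first bound in \eqref{eq:bounds}, and the second when $\mu\ge1$. When $\mu<1$, we use
\[
|U-1|\le\epsilon(V+|\log V|)+1\{V\le\mu\},\qquad\PP(V\le\mu)\le L\mu^{b/2}\le L\mu^{1/2}.
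\]
These give $|\operatorname{Cov}(V,U)|\le\E\{(V+\E V)|U-1|\}\le L(\epsilon+\mu^{1/2})$, which completes \eqref{eq:bounds}. In particular, each $\pi_j$ is integrable.

\medskip\noindent\textbf{Step 2: the regret tends to zero.}
Write $C=C_\pi$ and $C_j=C_{\pi_j}$, and put
\begin{align*}
G(x,\theta)&=t-\tfrac12|x-\theta|^2+\log\{\pi(\theta)/\pi(x)\},\\
f_j(x,\theta)&=\pi_j(\theta)\varphi(x-\theta)-\varphi_c\pi_j(x)
=\varphi_c\pi_j(x)\bigl\{e^{G(x,\theta)+q_j(\theta)-q_j(x)}-1\bigr\}.
\end{align*}
Then $C=\{G\ge0\}$ and $C_j=\{f_j\ge0\}$. By \eqref{eq:grad} and \eqref{eq:bounds}, the functions $\log\pi$ and $\log\pi_j$ are Lipschitz uniformly in $j$. So $C(x)$ and $C_j(x)$ lie in a ball of fixed radius about $x$. On this ball $a+|\theta|^2$ is comparable to $M$, and therefore $|q_j(\theta)-q_j(x)|\le LD_j(x)\le L$.

On the symmetric difference $C\triangle C_j$, zero lies between $G$ and $G+q_j(\theta)-q_j(x)$. Hence $|G|\le LD_j(x)$ and $|f_j|\le L\pi_j(x)D_j(x)$ there. By \eqref{eq:ray}, for any $\delta>0$ the part of the ball where $|G|\le\delta$ has volume at most $L\delta$. Thus $C(x)\triangle C_j(x)$ has volume at most $LD_j(x)$. Integrating radially in $x$, with $|x|^{p-2}\le M^{p/2-1}$, we obtain
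\begin{align}
\iint_{C\triangle C_j}|f_j|\,d\theta\,dx&\le L\int\pi_jD_j^2\,dx\notag\\
&\le L\int_a^\infty M^{-1-\epsilon}\left\{\epsilon^2+\min\left(\frac Mj,\frac jM\right)\right\}dM
\le L(\epsilon+j^{-\epsilon})\longrightarrow0 .\label{eq:regret}
\end{align}

\noindent\textbf{Step 3: comparison with a competitor.}
Let $C'$ have coverage at least that of $C$ for every $\theta$. If $\Vol C'(x)\le\Vol C(x)$ almost everywhere, then
\begin{equation}\label{eq:volcomp}
\int\pi_j(x)\Vol C'(x)\,dx\le\int\pi_j(x)\Vol C(x)\,dx<\infty .
\end{equation}
Suppose instead that $\gamma_0\ge1/2$ and that only the expected volumes are ordered. Then $\pi_j$ is a mixture, of finite total mass, of $N_p(0,AI)$ densities with $A>1$. The partition $A=(A-1)+1$ shows that $\pi_j(x)=\int\varphi(x-\theta)\,\nu_j(d\theta)$ for a finite positive measure $\nu_j$. Integrating the expected volumes against $\nu_j$ gives \eqref{eq:volcomp} again.

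In either case, integrating the coverages against $\pi_j$ and using \eqref{eq:volcomp} shows that $\iint_{C'}f_j\ge\iint_Cf_j$. These integrals converge absolutely. Therefore
\[
\iint_{C'\triangle C_j}|f_j|=\iint_{C_j}f_j-\iint_{C'}f_j
\le\iint_{C_j}f_j-\iint_Cf_j=\iint_{C\triangle C_j}|f_j| .
\]
Pointwise, $f_j\to f=\varphi_c\pi(x)(e^G-1)$, and $1_{C_j}\to1_C$ wherever $f\ne0$. Fatou's lemma and \eqref{eq:regret} give $\iint_{C'\triangle C}|f|=0$. By \eqref{eq:ray}, the set $\{f=0\}$ is null. So $C'\triangle C$ is null, which proves part 3.\qed

\subsection{Proof of Result \ref{res:struct}}\label{app:struct}

Let $\pi$ be the prior density of $\theta$, and let $P_s$ denote convolution with $N_p(0,sI)$. Applying $P_s$ to the mixture defining $\pi$ adds $s$ to the unstructured variance $A$. Since $w(A,B)\le w(A+s,B)$, we have $P_s\pi\le\pi$ everywhere.

The marginal density $m=P_1\pi$ is a finite Gaussian convolution, so it is smooth. It satisfies $m\le\pi$ and $P_sm\le m$. With $Z\sim N_p(0,I)$, positivity of $m$ and Taylor's formula give, as $s\to0$,
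\[
m(x)\ge\E\bigl[m(x+\sqrt sZ)\,1\{\sqrt s|Z|\le1\}\bigr]=m(x)+\frac s2\Delta m(x)+o(s).
\]
Thus $m$ is superharmonic. Finally,
\[
C^*(x)=\{\theta:\pi(\theta)\varphi(x-\theta)\ge\varphi_cm(x)\}
\supseteq\{\theta:m(\theta)\varphi(x-\theta)\ge\varphi_cm(x)\}=C_m(x),
\]
and the first condition of Result \ref{res:cov} applies to $m$.\qed

\end{document}
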